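\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\marg}{\mathtt{marg}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Strong spatial mixing implies approximate counting for multi-spin systems on graphs with bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

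\begin{abstract}
We prove that strong spatial mixing suffices for deterministic approximate counting. Consider any permissive $q$-spin system with a nonsingular interaction matrix, such as the Potts model or proper colorings with $q\ge\Delta+1$. If it exhibits strong spatial mixing on the graphs of maximum degree $\Delta$, at an exponential rate however slow, then its partition function has an FPTAS on these graphs. The same holds for every class of bounded-degree graphs that is closed under taking subgraphs and joining two graphs by a bridge.

The main step is probabilistic. Strong spatial mixing bounds the joint effect of the distant vertices on a given vertex. We show that on these classes it forces the \emph{sum} of their individual effects to decay at the same rate, although there are exponentially many of them.

As further consequences, strong spatial mixing implies (1) coupling independence and exact sampling in expected polynomial time, and (2) $O(n\log n)$ mixing of the Glauber dynamics under a standard irreducibility condition. Moreover, (3) the set of parameters at which it holds is open.
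\end{abstract}

\section{Introduction}

A \emph{$q$-spin system} is specified by a symmetric nonnegative $q\times q$ matrix $A$ and a positive vector $\lambda\in\R^q$. On a graph $G=(V,E)$, a configuration $\sigma\in[q]^V$ has weight
\[
w(\sigma)=\prod_{v\in V}\lambda(\sigma_v)\prod_{uv\in E}A(\sigma_u,\sigma_v).
\]
The sum of all weights is the \emph{partition function} $Z(G)$, and the normalized weights form the \emph{Gibbs measure}. In the \emph{Potts model}, $\lambda\equiv1$ and $A$ has entries $\beta\ge0$ on the diagonal and $1$ elsewhere. For $\beta=0$ the partition function counts proper $q$-colorings.

The correlation decay approach to counting is guided by the expectation that $Z(G)$ is easy to approximate whenever the system has \emph{strong spatial mixing} (SSM). This property says that the marginal at a vertex depends exponentially weakly on distant spins, even after an arbitrary set of nearby spins has been fixed. For $q=2$ the expectation is justified by the work of Weitz~\cite{Wei06}, who expressed every marginal on a graph as a marginal on its tree of self-avoiding walks.

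For $q\ge3$, trees need not be the worst case~\cite{Sly08}. Starting with Gamarnik and Katz~\cite{GK12}, correlation decay algorithms have instead required a particular recursion to contract. This is stronger than SSM, and the difference has repeatedly shown up in the results. For list colorings of triangle-free graphs, SSM with about $1.763\Delta$ colors was proved in~\cite{GKM15}, and an FPTAS in that range came only later, by a different method~\cite{LSS}. Yin and Zhang~\cite{YZ15} gave an FPTAS for the anti-ferromagnetic Potts model when $q>3(1-\beta)\Delta+1$, extended it to sparse graphs of unbounded degree, and pointed to a factor $2$ lost by the algorithmic recursion. Li and Yang~\cite{LY26} recovered this factor for colorings of random graphs. They also conjectured that, on suitably regular families of graphs, exponential SSM always gives a deterministic approximation scheme running in polynomial or quasi-polynomial time.

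General results in this direction have needed a second assumption. One option is geometric. On lattices and other graphs of subexponential growth, SSM yields rapid mixing and perfect sampling~\cite{DS87,DSVW04,FGY22,AJ22}. On planar graphs one can use the small treewidth of balls~\cite{YZ13}. The other option is a stronger kind of decay. Chen, Liu, Mani and Moitra~\cite{CLMM23} used the decay of \emph{total influence} alongside SSM, and Chen, Feng, Guo, Zhang and Zou~\cite{CFGZZ25} obtained an FPTAS from the related property of \emph{coupling independence}.

The obstacle in a general graph is volume. The sphere of radius $r$ may contain about $(\Delta-1)^r$ vertices. SSM says that the marginal at the center, as a function of the spins on the sphere, varies by at most $C\rho^r$, where $\rho$ may be very close to $1$. An algorithm makes a small error at each vertex of the sphere, so it needs a bound on the sum of their individual influences. A small range does not give such a bound: the majority of $N$ bits is bounded, but its influences sum to order $\sqrt N$.

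\subsection{Contributions}

We show that no second assumption is needed on the class of all graphs of maximum degree $\Delta$, or on many of its natural subclasses.

A nonempty class $\G$ of finite graphs of maximum degree at most $\Delta$ is \emph{bridge-closed} if it is closed under subgraphs and under the following operation: take two disjoint members, choose a vertex of degree less than $\Delta$ in each, and join the two vertices by an edge. Examples are all graphs of maximum degree at most $\Delta$, and those among them that are triangle-free, bipartite, planar, or of girth at least $g$.

A spin system is \emph{$k$-permissive} if for all $a_1,\dots,a_k\in[q]$ there is a spin $b$ with $A(a_i,b)>0$ for every $i$. This holds for all $k$ when $A$ is positive, and for colorings when $q\ge k+1$.

The \emph{influence} of $u$ on $v$ is the largest change, in total variation, that changing the spin of $u$ can cause in the marginal at $v$. Let $T(r)$ be the supremum of the sum of the influences on $v$ of the vertices at distance $r$ from $v$. The supremum is over all graphs in $\G$, all pinnings, and all unpinned $v$. Formal definitions are in Section~\ref{sec:prelim}.

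\begin{theorem}[Main theorem: spatial mixing]\label{thm:mix}
Let $q,\Delta\ge2$ and let $\G$ be a bridge-closed class with degree bound $\Delta$. For a $\Delta$-permissive spin system with $\det A\ne0$, the following are equivalent:
\begin{enumerate}
\item[(a)] the system has SSM on $\G$ at some rate $\rho<1$;
\item[(b)] $T(r)=O(\rho^r)$ for some $\rho<1$;
\item[(c)] $(1+R\ln\Delta)\,T(R)<1$ for some integer $R\ge1$.
\end{enumerate}
If one of (a), (b) holds at rate $\rho$, then the other holds at every rate $\rho'>\rho$. Each of the three conditions implies coupling independence.
\end{theorem}

The new implication is (a)$\Rightarrow$(b). It has the following algorithmic consequence.

\begin{theorem}[Main theorem: approximate counting]\label{thm:count}
In the setting of Theorem~\ref{thm:mix}, suppose that $A$ and $\lambda$ are rational and that SSM holds on $\G$. Then, on the graphs in $\G$, there is an FPTAS for the partition function and an exact sampler for the Gibbs measure with expected polynomial running time. If the system is $(\Delta+1)$-permissive, the Glauber dynamics on $n$-vertex graphs in $\G$ mixes in $O(n\log n)$ steps.
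\end{theorem}

The Potts matrix has eigenvalues $q-1+\beta$ and $\beta-1$. So the theorems apply to the Potts model for every $\beta>0$ with $\beta\neq1$, and to colorings for every $q\ge\Delta+1$. For these models, any proof of SSM on a bridge-closed class now gives an FPTAS in exactly the same range of parameters. In the other direction, unless $\mathrm{P}=\mathrm{NP}$, approximate counting on such a class can be NP-hard only where SSM fails.

The equivalence also shows that SSM is stable under perturbation.

\begin{corollary}\label{cor:open}
In the setting of Theorem~\ref{thm:mix}, if $(A,\lambda)$ has SSM on $\G$, then so does every sufficiently close system $(A',\lambda')$ in which $A'$ has the same zero entries as $A$.
\end{corollary}

\begin{remark*}
Theorem~\ref{thm:count} proves the conjecture of Li and Yang, with polynomial running time, for bounded-degree bridge-closed classes. We use the standard form of SSM, with a constant prefactor. We do not treat unbounded degrees, singular matrices, or the weaker form of SSM in~\cite{YZ15,LY26} that allows a prefactor polynomial in $|V|$. That form places no restriction on a family of graphs of logarithmic diameter. We also do not enlarge the range of parameters in which SSM is known.
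\end{remark*}

\subsection{Techniques}

Suppose that some graph has large total influence from a distant sphere. It acts as an amplifier for small perturbations. SSM on that one graph gives no contradiction, since the amplifier may saturate at a tiny amplitude. In a bridge-closed class, however, we can feed the outputs of copies of the amplifier into the inputs of another copy, and repeat. For such cascades, nonlinear stability does bound the linear gain (Lemma~\ref{lem:tower}). This is a version of the principle of linearized stability from dynamical systems.

There are two difficulties in building a cascade. First, the output of one stage may vary in a direction to which the next stage is insensitive. We observe that the transfer maps of two-terminal graphs act on $\bigwedge^2\R^q$ as an algebra closed under adjoints. The space therefore splits into irreducible pieces, and within each piece a fixed finite set of graphs converts any direction into any other. A similar use of irreducibility is familiar from the study of matrix products~\cite{Fen09}. The result is a bounded set of rooted graphs, which we call \emph{probes}, that detect influence in all directions and that no graph can amplify (Lemma~\ref{lem:probe}).

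Second, attaching probes changes the Gibbs measure whose influences we want to bound, and there may be no spare degree at which to attach them. We resolve this by writing the original measure exactly as a mixture of measures that carry probes. For each vertex of the sphere we reveal a noisy observation of its neighbors. The observation is designed so that conditioning on it deletes the vertex and, with constant probability, leaves a probe in its place. This is in the spirit of the Edwards--Sokal coupling~\cite{ES88} and of localization schemes~\cite{CE22}. If the vertices are revealed in random order, the $i$th one carries a $1/i$ share of the total gain of the first $i$. The volume of the sphere then enters only through a harmonic sum (Lemma~\ref{lem:round}).

Revealing a sphere in random order is an idea from~\cite{CLMM23}, also used in~\cite{CFGZZ25}, where decay of total influence is the hypothesis. Once Theorem~\ref{thm:mix} is proved, the FPTAS follows from the linear programming algorithm of~\cite{CFGZZ25}. We give a short direct algorithm instead, because it also proves (c)$\Rightarrow$(a) and Corollary~\ref{cor:open}.

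\section{Preliminaries}\label{sec:prelim}

Throughout, $\G$, $A$ and $\lambda$ are as in Theorem~\ref{thm:mix}. The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on $A,\lambda,\Delta,\G$ and the constants in the SSM hypothesis. In particular, they never depend on the parameters $R$ and $N$ used below. For a real function $F$ we write $\osc F=\sup F-\inf F$.

\paragraph{Instances and spatial mixing.}
An \emph{instance} is a triple $\Omega=(G,\Lambda,\tau)$ with $G=(V,E)\in\G$, $\Lambda\subseteq V$ and $\tau\in[q]^\Lambda$. Vertices in $\Lambda$ are \emph{pinned} and the others are \emph{free}. The Gibbs measure $\mu_\Omega$ is the weighted distribution on extensions of $\tau$, where edges between two pinned vertices are left out of the weight. By permissiveness, the free vertices can be assigned greedily, so $\mu_\Omega$ is always defined. We write $\mu_{\Omega,v}$ for its marginal at $v$, and $\Omega^\eta$ for the instance in which a further assignment $\eta$ is pinned. A vertex is \emph{open} if it is free and has degree less than $\Delta$.

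\begin{definition}[strong spatial mixing]
The system has \emph{SSM at rate $\rho\in(0,1)$} on $\G$ if there is a constant $C$ such that, for all instances $\Omega=(G,\Lambda,\tau)$ and $\Omega'=(G,\Lambda,\tau')$ and all free $v$,
\[
\dtv(\mu_{\Omega,v},\mu_{\Omega',v})\le C\rho^{\dist(v,D)},\qquad D=\{u\in\Lambda:\tau_u\ne\tau'_u\}.
\]
\end{definition}

It is equivalent to require this only for pinnings that extend to configurations of positive weight. To see this, delete $\Lambda$ and give each free vertex one pinned leaf for each pinned neighbor it had. The new graph is in $\G$, the marginals are unchanged, distances do not decrease, and every assignment of the leaves extends.

\paragraph{Influence.}
For a free vertex $u$ and a real function $\phi$ of the configuration, let
\[
I_\Omega(u;\phi)=\osc_a\E_\Omega[\phi\mid\sigma_u=a],
\]
where $a$ ranges over the spins of positive probability at $u$. Let $I_\Omega(u\to v)$ be the largest total variation distance between the laws of $\sigma_v$ given two such values of $\sigma_u$. Then
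\[
T(r)=\sup_{\Omega,\ v\text{ free}}\ \sum_{u\text{ free}:\ \dist(u,v)=r}I_\Omega(u\to v).
\]
A function is \emph{$1$-Lipschitz} if changing one spin changes its value by at most $1$. By Kantorovich duality, \emph{coupling independence} is the statement that $I_\Omega(v;g)$ is bounded by a constant, uniformly over instances, free vertices $v$ and $1$-Lipschitz functions $g$.

\paragraph{Local feasibility.}
An assignment of a set $Y$ of free vertices is \emph{locally feasible} if it gives positive weight to every edge inside $Y$ and every edge from $Y$ to a pinned vertex.

\begin{lemma}\label{lem:lower}
If $|Y|\le\Delta$, every locally feasible assignment of $Y$ has probability at least $c$. All other assignments have probability $0$.
\end{lemma}
\begin{proof}
Condition on all spins outside $Y$ and its neighborhood. A locally feasible assignment of $Y$ extends greedily to the free neighbors of $Y$. The conditional measure involves boundedly many vertices and edges, so this extension has probability at least $c$. The second claim is immediate.
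\end{proof}

The next lemma reduces the influence of a whole neighborhood to influences of open vertices.

\begin{lemma}\label{lem:nbhd}
Let $x$ be a free vertex of $\Omega$, let $Y$ be its set of free neighbors, and let $\phi$ be a function that does not depend on $\sigma_x$. Put $F(\zeta)=\E_\Omega[\phi\mid\sigma_Y=\zeta]$ for locally feasible $\zeta$. Then
\[
I_\Omega(x;\phi)\le\osc F\le q^\Delta\max_{y,\eta}I_{(\Omega-x)^\eta}(y;\phi),
\]
where $y\in Y$, $\eta$ is a locally feasible assignment of $Y\setminus\{y\}$, and $\Omega-x$ is the instance with $x$ deleted. For $Y=\emptyset$ all three terms are read as $0$.
\end{lemma}
\begin{proof}
By the Markov property, $\E[\phi\mid\sigma_x=a]$ is an average of values of $F$. This gives the first inequality. Also, $F$ is the same in $\Omega$ and in $\Omega-x$. Since $Y$ has at most $q^\Delta$ assignments, it suffices to connect any two locally feasible assignments $\zeta,\zeta'$ by single-vertex changes through locally feasible ones.

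Process the vertices $y\in Y$ in turn. First give each unprocessed neighbor $y'\in Y$ of $y$ a spin that is compatible with $\zeta'_y$, with the current spins of its neighbors in $Y$, and with its pinned neighbors. This is possible because $y'$ has at most $\Delta-1$ neighbors other than $x$. Then set the spin of $y$ to $\zeta'_y$.
\end{proof}

\section{Recursion}\label{sec:rec}

In this section and the next we assume SSM at rate $\rho$. Here we study graphs that are built recursively by adding bridges.

A \emph{branch} $P$ is an instance with a distinguished open vertex, its \emph{root}. Let $m_P$ be the marginal at the root, and call $h_P=Am_P$ the \emph{message} of $P$. To \emph{attach} $P$ to an open vertex $y$ of another instance is to join the root to $y$ by an edge. The result is again an instance, because $\G$ is bridge-closed. The effect on the original vertices is to multiply the weight by $h_P(\sigma_y)$.

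For each spin $a$, permissiveness gives a spin that is compatible with $a$ and with all pinned neighbors of the root. So Lemma~\ref{lem:lower} implies
\begin{equation}\label{eq:message}
c\le h_P(a)\le C\qquad\text{for all branches $P$ and all $a\in[q]$.}
\end{equation}

\subsection{Towers}

Fix integers $R\ge2$ and $N\ge1$. A \emph{cell} is a branch with at most $N$ marked open vertices, its \emph{sockets}, each at distance at least $R$ from the root. There is no bound on the size of a cell. A \emph{tower of height $0$} is a single free vertex, called a \emph{leaf}. A \emph{tower of height $k+1$} is obtained from a cell by attaching a tower of height $k$ to each socket. The leaves of a tower of height $k$ are at distance at least $kR$ from its root.

In this subsection we allow each leaf $\ell$ to carry an arbitrary nonzero field $\theta_\ell\in\R^q_{\ge0}$ in place of $\lambda$. A \emph{direction} is a function $X=\sum_\ell g_\ell(\sigma_\ell)$ with $\osc g_\ell\le1$ for each leaf. Define
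\[
\gamma_k=\sup I(\mathrm{root};X),
\]
where the supremum is over all towers of height $k$, all leaf fields and all directions. Thus $\gamma_0=1$ and $\gamma_k\le N^k$.

\begin{lemma}\label{lem:tower}
$\limsup_{k\to\infty}\gamma_k^{1/k}\le\rho^R$.
\end{lemma}
\begin{proof}
Consider a tower of height $k$ with root $v$ and a direction $X$. Let $V_j$ be the set of roots of its subtowers of height $j$. Each subtower meets the rest of the graph only through its root. Hence
\[
X_j:=\E[X\mid\sigma_{V_j},\dots,\sigma_{V_k}]=\sum_{w\in V_j}\phi_w(\sigma_w),\qquad\osc\phi_w\le\gamma_j .
\]
Summing out these subtowers leaves a tower of height $k-j$ with leaf set $V_j$ and new leaf fields. Therefore
\begin{equation}\label{eq:top}
I\Big(v;\sum_{w\in V_j}\psi_w(\sigma_w)\Big)\le\gamma_{k-j}\max_w\osc\psi_w\qquad\text{for all functions }\psi_w.
\end{equation}
Taking $\psi_w=\phi_w$ shows $\gamma_k\le\gamma_{k-j}\gamma_j$. By Fekete's lemma, $\Gamma=\lim\gamma_k^{1/k}$ exists.

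Next we bound the conditional variance of $X$. The law of total variance gives
\[
\Var(X\mid\sigma_v)=\sum_{j=1}^k\E\big[\Var(X_{j-1}\mid\sigma_{V_j},\dots,\sigma_{V_k})\ \big|\ \sigma_v\big].
\]
Given their roots, the subtowers of height $j$ are independent, and each contains at most $N$ vertices of $V_{j-1}$. So the inner variance has the form $\sum_{w\in V_j}\psi_w(\sigma_w)$ with $0\le\psi_w\le N^2\gamma_{j-1}^2$. By \eqref{eq:top},
\begin{equation}\label{eq:second}
\osc_a\Var(X\mid\sigma_v=a)\le N^2\sum_{j=1}^k\gamma_{k-j}\gamma_{j-1}^2=:S_k .
\end{equation}

Let $k\ge1$. For $t\in\R$, tilt the measure by $e^{tX}$, which only changes the leaf fields. Let $m_t$ be the resulting marginal at $v$. It is a convex combination of marginals obtained by pinning all leaves. No leaf is adjacent to $v$, so by Lemma~\ref{lem:lower} these marginals have a common support and are at least $c$ on it. By SSM, any two of them differ by at most $C\rho^{kR}$. Hence, for $a,b$ in the support, the function $F(t)=\ln m_t(a)-\ln m_t(b)$ satisfies $\osc F\le C\rho^{kR}$ on the whole real line.

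We have $F'(0)=\E[X\mid\sigma_v=a]-\E[X\mid\sigma_v=b]$. Similarly, $F''(t)$ is the difference of the two conditional variances under the tilted measure, so $|F''(t)|\le S_k$ for all $t$ by \eqref{eq:second}. Taylor's theorem gives $|F'(0)|\le\osc F/t+tS_k/2$ for every $t>0$. Optimizing over $t$ and taking suprema,
\[
\gamma_k^2\le C\rho^{kR}S_k .
\]
For each $\eps>0$ we have $\gamma_j=O((\Gamma+\eps)^j)$, so $\limsup S_k^{1/k}\le\max\{\Gamma,\Gamma^2\}$. Thus $\Gamma^2\le\rho^R\max\{\Gamma,\Gamma^2\}$. Since $\rho^R<1$, this forces $\Gamma\le\rho^R$.
\end{proof}

\subsection{Probes}

A \emph{link} $L$ is an instance with two distinct open vertices, an \emph{output} $s$ and an \emph{input} $t$. We also count the single free vertex, with $s=t$, as a link. The \emph{matrix} of $L$ is $M_L(a,b)=\mu_L(\sigma_s=a,\sigma_t=b)$.

\begin{lemma}\label{lem:probe}
There are constants $K$ and $C$ such that, for all $R\ge2$ and $N\ge1$, there exist branches $P_1,\dots,P_K$, called probes, and nonnegative functions $\Phi_1,\dots,\Phi_K$ on links with the following properties.
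\begin{enumerate}
\item[(i)] For every link $L$ and every spin $a$, $\ I_L(t;\one[\sigma_s=a])\le C\sum_{p=1}^K\Phi_p(L)$.
\item[(ii)] Let $\Omega$ be an instance with an open vertex $v$. Let $y_1,\dots,y_k$, where $k\le N$, be distinct open vertices at distance at least $R$ from $v$, and let $p_1,\dots,p_k\in[K]$. Let $L_i$ be the link with output $v$ and input $y_i$ obtained by attaching $P_{p_{i'}}$ to $y_{i'}$ for every $i'\ne i$. Then
\[
\sum_{i=1}^k\Phi_{p_i}(L_i)\le C\rho^R.
\]
\end{enumerate}
\end{lemma}

The probes depend on $R$ and $N$, but $K$, $C$ and the bounds in \eqref{eq:message} do not.

\begin{proof}
\emph{Step 1: the algebra of links.}
Let $D=\mathrm{diag}(\lambda)$. Give $\R^q$ the inner product $x^{\mathsf T}Dy$, and give $\bigwedge^2\R^q$ the induced one. A matrix $Q$ acts on $\bigwedge^2\R^q$ by $(\wedge^2Q)(x\wedge y)=Qx\wedge Qy$. The map $Q\mapsto\wedge^2Q$ respects products and adjoints. For a link $L$ put $\widehat L=\wedge^2(AM_L)$, and let $\mathcal A$ be the linear span of these operators.

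Joining the input of $L$ to the output of $L'$ by an edge gives a link whose matrix is a positive multiple of $M_LAM_{L'}$. So $\mathcal A$ is closed under products. The one-vertex link shows that $\mathcal A$ contains the invertible operator $\wedge^2(AD)$. By the Cayley--Hamilton theorem, $\mathcal A$ also contains its inverse and the identity. The adjoint of $AM_L$ is
\[
D^{-1}M_L^{\mathsf T}AD=(AD)^{-1}(AM_L^{\mathsf T})(AD),
\]
and $M_L^{\mathsf T}$ is the matrix of the reversed link. Hence $\mathcal A$ is closed under adjoints.

Let $h_0$ be the message of the one-vertex branch, and let $W$ be the smallest $\mathcal A$-invariant subspace containing $h_0\wedge\R^q$. Orthogonal complements of invariant subspaces are invariant. So $W$ is an orthogonal sum of nonzero irreducible subspaces $W_1,\dots,W_d$, and the projections $\Pi_j:W\to W_j$ commute with $\mathcal A$.

Fix links $B_1,\dots,B_r$ such that $\widehat B_1,\dots,\widehat B_r$ span $\mathcal A$. For a unit vector $\xi\in W_j$, irreducibility implies that the vectors $\widehat B_l\xi$ span $W_j$. By compactness of the unit sphere of $W_j$,
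\begin{equation}\label{eq:irr}
\big\|Q|_{W_j}\big\|\le C\sum_{l=1}^r\|Q\widehat B_l\xi\|\qquad\text{for all }Q\in\mathcal A\text{ and all unit }\xi\in W_j.
\end{equation}
Nothing in this step depends on $R$ or $N$. We set $K=dr$.

\emph{Step 2: derivatives of messages.}
Consider a branch with message $h$ and root $v$, in which branches with messages $h_1,\dots,h_k$ are attached at $y_1,\dots,y_k$. Let $L_i$ be the link with output $v$ and input $y_i$ obtained by removing the $i$th of these. For each $i$,
\[
h=AM_{L_i}h_i/z_i,\qquad z_i=\one^{\mathsf T}M_{L_i}h_i,
\]
and $c\le z_i\le C$ by \eqref{eq:message}. Suppose that the $h_i$ vary smoothly with a parameter. The derivative of $z_i$ contributes only a multiple of $h$ to $\dot h$, so the chain rule gives
\begin{equation}\label{eq:chain}
h\wedge\dot h=\sum_{i=1}^kz_i^{-2}\,\widehat L_i(h_i\wedge\dot h_i).
\end{equation}

From now on all leaves of towers carry the field $\lambda$, so that towers are branches. Given a tower and a direction $X$, tilt the measure by $e^{tX}$, and define the \emph{tangent} $\xi=h\wedge\dot h$ at $t=0$. Replacing $X$ by $-X$ negates the tangent. The tangents at height $0$ span $h_0\wedge\R^q$, because $A$ is invertible. By \eqref{eq:chain}, all tangents lie in $W$.

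Let $s_j(k)$ be the supremum of $\|\Pi_j\xi\|$ over all towers of height $k$ and all directions. The root marginal satisfies $\dot m(a)=m(a)(\E[X\mid\sigma_v=a]-\E X)$, and so $s_j(k)\le C\gamma_k$. We have $s_j(0)>0$, since otherwise $\Pi_j$ would vanish on all of $W$. A tower whose cells are paths multiplies the tangent of its leaf by a positive multiple of a power of $\wedge^2(AD)$. This operator is invertible and commutes with $\Pi_j$, so $s_j(k)>0$ for every $k$.

\emph{Step 3: the probes.}
By Lemma~\ref{lem:tower}, for each $j$ there is a height $k_j$ with
\begin{equation}\label{eq:stall}
s_j(k_j+1)\le2\rho^Rs_j(k_j).
\end{equation}
Otherwise we would have $s_j(k)\ge(2\rho^R)^ks_j(0)$ for all $k$. Choose a tower $\mathcal T_j$ of height $k_j$ and a direction whose tangent has a projection $\xi_j\in W_j$ with $\|\xi_j\|\ge s_j(k_j)/2$.

The probes are indexed by the pairs $p=(j,l)\in[d]\times[r]$. The probe $P_{(j,l)}$ is the link $B_l$ with $\mathcal T_j$ attached to its input, rooted at its output. Define
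\[
\Phi_{(j,l)}(L)=\|\widehat L\widehat B_l\xi_j\|\,/\,\|\xi_j\|.
\]

\emph{Step 4: proof of (i).}
By \eqref{eq:irr}, $\|\widehat L|_W\|\le C\sum_p\Phi_p(L)$. Write $M_Lh_0=z\pi$, where $\pi$ is a probability vector and $z\ge c$. For a spin $b$ of positive probability at $t$, let $\pi_b$ be the law of $\sigma_s$ given $\sigma_t=b$. With $e_b$ the $b$th coordinate vector,
\[
\widehat L(h_0\wedge e_b)=z\,\mu_L(\sigma_t=b)\,(\wedge^2A)(\pi\wedge\pi_b).
\]
Here $h_0\wedge e_b\in W$, the operator $\wedge^2A$ is invertible, and $\mu_L(\sigma_t=b)\ge c$. So $\|\pi\wedge\pi_b\|\le C\|\widehat L|_W\|$. Contracting $\pi\wedge\pi_b$ with the all-ones functional gives $\pi_b-\pi$. Hence $\|\pi_b-\pi\|\le C\|\widehat L|_W\|$ for every $b$, which proves (i).

\emph{Step 5: proof of (ii).}
Attach all $k$ probes to $\Omega$, and fix $j$. We regard the result as a tower of height $k_j+1$ with root $v$. Its subtowers are the copies of $\mathcal T_j$ inside the probes of types $(j,\cdot)$. Everything else, including the other probes, forms its top cell. This cell has at most $N$ sockets, all at distance at least $R$ from $v$.

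On each copy of $\mathcal T_j$ use the chosen direction, multiplied by a sign that we are free to choose. By two applications of \eqref{eq:chain}, the tangent $\xi$ of the whole tower satisfies
\[
\Pi_j\xi=\sum_{i:\ p_i=(j,l_i)}\pm\,\alpha_i\,\widehat L_i\widehat B_{l_i}\xi_j,\qquad\alpha_i\ge c .
\]
For any vectors $x_i$ in a Euclidean space of dimension at most $q^2$, there are signs with $\|\sum\pm x_i\|\ge q^{-2}\sum\|x_i\|$. Indeed, it suffices to align the signs in the coordinate with the largest absolute sum. Using \eqref{eq:stall}, we obtain
\[
\sum_{i:\ p_i=(j,l_i)}\|\widehat L_i\widehat B_{l_i}\xi_j\|\le Cs_j(k_j+1)\le C\rho^R\|\xi_j\|.
\]
Dividing by $\|\xi_j\|$ and summing over $j$ proves (ii).
\end{proof}

\section{Total Influence}\label{sec:infl}

We now prove the implication (a)$\Rightarrow$(b) of Theorem~\ref{thm:mix}. Fix an integer $n$. For $r\ge0$ let $J(r)$ be the supremum of $I_\Omega(v;g)$ over all instances $\Omega$, all open vertices $v$, and all $1$-Lipschitz functions $g$ of the spins in a set $U$ with $|U|\le n$ and $\dist(v,U)\ge r$. The only role of $n$ is to ensure that $J(r)\le n$ is finite. No constant will depend on it.

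Fix $R\ge2$, put $N=\Delta^{R+1}$, and take the probes given by Lemma~\ref{lem:probe}. The following lemma removes a well-separated set of vertices while changing a covariance very little.

\begin{lemma}\label{lem:round}
Let $v$ be an open vertex of $\Omega$ and let $f=\one[\sigma_v=a]$. Let $g$ be a $1$-Lipschitz function of the spins in a set $U$ with $|U|\le n$. Let $S$ be a set of at most $N$ free vertices at pairwise distance at least $3$, with $\dist(v,S)\ge R+1$ and $\dist(S,U)\ge r+1$. Then there is a random instance $\Omega'$ such that
\[
\big|\Cov_\Omega(f,g)-\E\,\Cov_{\Omega'}(f,g)\big|\le CR\rho^RJ(r).
\]
It is obtained from $\Omega$ by deleting $S$, pinning some neighbors of $S$, and attaching probes to others.
\end{lemma}

\begin{proof}
\emph{Labels.} For $x\in S$ let $Y_x$ be its set of free neighbors. These sets are disjoint from each other and from $S\cup\{v\}$. Summing out the spin of $x$ produces the factor
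\[
w_x(\sigma_{Y_x})=\sum_{b\in[q]}\lambda(b)\prod_{y\sim x}A(b,\sigma_y),
\]
which lies between $c$ and $C$ by permissiveness.

Sample $\sigma$ from $\mu_\Omega$. Then give each $x\in S$ a random \emph{label}, independently given $\sigma$. For each $y\in Y_x$ and $p\in[K]$, the label is the triple $(y,p,\sigma_{Y_x\setminus\{y\}})$ with probability
\[
\eps_0\,h_{P_p}(\sigma_y)\,/\,w_x(\sigma_{Y_x}).
\]
With the remaining probability the label is $\sigma_{Y_x}$. By \eqref{eq:message}, we can take $\eps_0>0$ to be a constant, independent of $R$, for which these probabilities sum to at most $1$.

Conditioning on the label of $x$ has a simple effect on the law of the other spins. A label $\zeta\in[q]^{Y_x}$ deletes $x$ and pins $Y_x$ to $\zeta$. A label $(y,p,\eta)$ replaces the factor $w_x$ by
\[
\eps_0\,h_{P_p}(\sigma_y)\,\one[\sigma_{Y_x\setminus\{y\}}=\eta].
\]
So it deletes $x$, pins $\eta$, and attaches $P_p$ to $y$. The attachment is allowed because $y$ has lost its edge to $x$.

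Reveal the labels in a uniformly random order $x_1,x_2,\dots$, chosen independently of everything else. Let $\Omega_i$ be the instance that describes the conditional law after $i$ steps, and put $\Omega'=\Omega_{|S|}$. Note that $\Omega_i$ depends only on the set $S_i=\{x_1,\dots,x_i\}$ and its labels. Distances between the remaining original vertices never decrease.

\emph{One step.} Let $f_i=\E_{\Omega_i}f$ and $g_i=\E_{\Omega_i}g$. For each fixed order these are martingales, so
\begin{equation}\label{eq:cov}
\Cov_\Omega(f,g)-\E\,\Cov_{\Omega'}(f,g)=\sum_{i=1}^{|S|}\E\big[(f_i-f_{i-1})(g_i-g_{i-1})\big].
\end{equation}
Condition on the order and the first $i-1$ labels, and write $x=x_i$. For $\phi\in\{f,g\}$ let $F_\phi(\zeta)=\E_{\Omega_{i-1}}[\phi\mid\sigma_{Y_x}=\zeta]$. The label of $x$ depends on $\sigma$ only through $\sigma_{Y_x}$. Hence $\phi_i$ and $\phi_{i-1}$ are both averages of values of $F_\phi$, and $|\phi_i-\phi_{i-1}|\le\osc F_\phi$.

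After $x$ is deleted, each $y\in Y_x$ is open and at distance at least $r$ from $U$. So Lemma~\ref{lem:nbhd} gives
\begin{equation}\label{eq:gstep}
\osc F_g\le q^\Delta J(r).
\end{equation}

To bound $\osc F_f$ we use the probes. Suppose that $x'\in S_i$ has a label $(y,p,\eta)$. Let $L$ be the link with output $v$ and input $y$ obtained from $\Omega_i$ by removing the probe at $y$, and put $\Psi_i(x')=\Phi_p(L)$. For a label of the other kind put $\Psi_i(x')=0$.

When $x'=x$, the link $L$ is $(\Omega_{i-1}-x)^\eta$, which does not depend on $p$. By Lemma~\ref{lem:lower} and \eqref{eq:message}, each label $(y,p,\eta)$ with $\eta$ locally feasible in $\Omega_{i-1}$ has conditional probability at least $c$. Lemmas~\ref{lem:nbhd} and~\ref{lem:probe}(i) now give
\begin{equation}\label{eq:fstep}
\osc F_f\le C\sum_{y,\eta,p}\Phi_p\big((\Omega_{i-1}-x)^\eta\big)\le C\,\E\big[\Psi_i(x_i)\ \big|\ \text{the order and the first $i-1$ labels}\big].
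\end{equation}

\emph{Summing the steps.} The probes added in the first $i$ steps are attached at distance at least $R$ from $v$. By Lemma~\ref{lem:probe}(ii), we always have
\[
\sum_{x'\in S_i}\Psi_i(x')\le C\rho^R .
\]
The function $\Psi_i$ depends only on $S_i$ and its labels. Given these, $x_i$ is uniform in $S_i$. Therefore $\E\,\Psi_i(x_i)\le C\rho^R/i$. By \eqref{eq:gstep} and \eqref{eq:fstep}, the sum in \eqref{eq:cov} has absolute value at most
\[
C\rho^RJ(r)\sum_{i=1}^N\frac1i\le CR\rho^RJ(r).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:decay}
For every $\rho'\in(\rho,1)$ there is a constant $C'$, independent of $n$, such that $J(r)\le C'(\rho')^r$ for all $r\ge0$.
\end{proposition}
\begin{proof}
Let $v$ be an open vertex of $\Omega$, and let $g$ and $U$ be as in the definition of $J(r+R+2)$. The sphere of radius $R+1$ around $v$ has at most $N$ vertices and is at distance at least $r+1$ from $U$. Color it greedily with $\Delta^2+1$ colors so that vertices of the same color are at distance at least $3$.

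Let $f=\one[\sigma_v=a]$. Apply Lemma~\ref{lem:round} once for each color, taking $S$ to be the vertices of that color that are still free. Its hypotheses persist, because $v$ stays open and distances between original vertices do not decrease. At the end, every vertex of the sphere is deleted or pinned. The probes create no new paths between original vertices, so $f$ and $g$ are then independent. Thus $|\Cov_\Omega(f,g)|\le CR\rho^RJ(r)$.

We have $\E[g\mid\sigma_v=a]-\E g=\Cov(f,g)/\mu_{\Omega,v}(a)$. So Lemma~\ref{lem:lower} gives
\begin{equation}\label{eq:contract}
J(r+R+2)\le\vartheta J(r),\qquad\vartheta=CR\rho^R,
\end{equation}
with $C$ independent of $R$. Fix $R$ so large that $\vartheta\le\min\{\frac12,(\rho')^{R+2}\}$.

It remains to bound $J(0)$. The ball of radius $R+1$ around $v$ has at most $\Delta^{R+2}$ vertices. Replacing the arguments of $g$ in this ball by fixed spins changes $g$ by at most $\Delta^{R+2}$ at every point. Hence
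\[
J(0)\le2\Delta^{R+2}+J(R+2)\le2\Delta^{R+2}+\tfrac12J(0).
\]
Since $J(0)$ is finite, $J(0)\le4\Delta^{R+2}$. The function $J$ is nonincreasing, so iterating \eqref{eq:contract} finishes the proof.
\end{proof}

\begin{proof}[Proof of (a)$\Rightarrow$(b) and of coupling independence in Theorem~\ref{thm:mix}]
Let $v$ be any free vertex. Let $g$ be a $1$-Lipschitz function of the spins at distance at least $r\ge1$ from $v$. Lemma~\ref{lem:nbhd} and Proposition~\ref{prop:decay}, with $n=|V|$, give
\begin{equation}\label{eq:general}
I_\Omega(v;g)\le q^\Delta C'(\rho')^{r-1}.
\end{equation}
For a general $1$-Lipschitz function, replace $\sigma_v$ by a fixed spin and use $r=1$. This gives $I_\Omega(v;g)\le2+q^\Delta C'$, which is coupling independence.

By Lemma~\ref{lem:lower},
\[
I_\Omega(u\to v)\le C\sum_{a,b}\big|\Cov(\one[\sigma_v=a],\one[\sigma_u=b])\big|.
\]
Fix $a$, and sum these absolute covariances over $b$ and over the free $u$ at distance $r$ from $v$. The sum equals $2\,\Cov(\one[\sigma_v=a],g)$, where $g=\frac12\sum_{u,b}\pm\one[\sigma_u=b]$ for suitable signs. This $g$ is $1$-Lipschitz, and the covariance is at most $I_\Omega(v;g)$. So \eqref{eq:general} gives $T(r)=O((\rho')^r)$.
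\end{proof}

\section{Approximate Counting and Sampling}\label{sec:alg}

Condition (b) clearly implies (c). In this section we assume (c), fix a corresponding $R$, and put
\[
\kappa=(1+R\ln\Delta)\,T(R)<1 .
\]

\subsection{Estimating the marginals}

An \emph{estimator} $\hat p$ assigns to each instance $\Omega$ and free vertex $u$ a distribution $\hat p(\Omega,u)$ on the locally feasible spins of $u$. Its \emph{error} is $\sup_{\Omega,u}\dtv(\hat p(\Omega,u),\mu_{\Omega,u})$.

From $\hat p$ we build a new estimator $\hat p^+$. Given $\Omega$ and $v$, let $S$ be the set of free vertices at distance exactly $R$ from $v$. List $S$ in a uniformly random order $u_1,\dots,u_m$. For $i=1,\dots,m$, draw the spin $\eta_i$ of $u_i$ from $\hat p(\Omega^{\eta_{<i}},u_i)$. Define
\[
\hat p^+(\Omega,v)=\E\,\mu_{\Omega^\eta,v}.
\]
Once $S$ is pinned, the marginal at $v$ is determined by the ball of radius $R$. The expectation is a sum over boundedly many orders and assignments. So $\hat p^+(\Omega,v)$ can be computed deterministically from a bounded number of values of $\hat p$.

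\begin{lemma}\label{lem:step}
If $\hat p$ has error at most $\eps$, then $\hat p^+$ has error at most $\kappa\eps$.
\end{lemma}
\begin{proof}
Let $\nu_i=\E\,\mu_{\Omega^{\eta_{\le i}},v}$, so that $\nu_0=\mu_{\Omega,v}$ and $\nu_m=\hat p^+(\Omega,v)$. Condition on $u_1,\dots,u_i$ and $\eta_{<i}$. If $\eta_i$ were drawn from its true marginal, pinning it would leave the expected marginal at $v$ unchanged. Therefore
\[
\dtv(\nu_i,\nu_{i-1})\le\eps\,\E\,I_{\Omega^{\eta_{<i}}}(u_i\to v).
\]
Given the first $i-1$ vertices and their spins, $u_i$ is uniform among the remaining $m-i+1$ vertices of $S$. So the expectation is at most $T(R)/(m-i+1)$. Now sum over $i$ and use $m\le\Delta^R$.
\end{proof}

Let $\marg_0(\Omega,v)$ be the uniform distribution on the locally feasible spins of $v$, and let $\marg_{\ell+1}=\marg_\ell^+$. By Lemma~\ref{lem:step}, $\marg_\ell$ has error at most $\kappa^\ell$. For rational $A$ and $\lambda$, the number of recursive calls and the length of the numbers involved both grow by a constant factor per level. Hence every marginal can be estimated within $\eps$ in time polynomial in $|V|$ and $1/\eps$.

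\begin{proof}[Proof of (c)$\Rightarrow$(a) in Theorem~\ref{thm:mix}]
The value $\marg_\ell(\Omega,v)$ depends only on the pinned spins within distance $\ell R+1$ of $v$. If two pinnings agree there, their marginals at $v$ differ by at most $2\kappa^\ell$. So SSM holds at every rate that is at least $\kappa^{1/R}$. If $T(r)=O(\rho^r)$, then taking $R$ large makes $\kappa^{1/R}$ smaller than any given $\rho'>\rho$. This completes the proof of Theorem~\ref{thm:mix}.
\end{proof}

\subsection{Counting and sampling}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By Theorem~\ref{thm:mix}, condition (c) holds. Let $V=\{v_1,\dots,v_n\}$, and find a configuration $\tau$ of positive weight greedily. Then
\[
Z(G)=w(\tau)\prod_{i=1}^n\mu\big(\sigma_{v_i}=\tau_{v_i}\ \big|\ \sigma_{v_j}=\tau_{v_j}\text{ for all }j<i\big)^{-1}.
\]
Each conditional probability is at least $c$ by Lemma~\ref{lem:lower}. Estimating each within additive error $c\eps/(4n)$ gives $Z(G)$ within a factor $1\pm\eps$. This is the FPTAS.

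For sampling we use the rejection method of Jerrum, Valiant and Vazirani~\cite{JVV86}. Compute $\widehat Z$ within a factor $2$ of $Z(G)$. Draw the spins one at a time from estimates with error at most $c/(4n)$. The probability $\widehat\mu(\sigma)$ of the outcome can be computed exactly, and it is within a factor $e^{1/2}$ of $\mu(\sigma)$. Accept $\sigma$ with probability $w(\sigma)/(4\widehat Z\widehat\mu(\sigma))\le1$, and otherwise repeat. An accepted sample has law exactly $\mu$, and each attempt succeeds with probability $Z(G)/(4\widehat Z)\ge1/8$.

For the Glauber dynamics we use the following theorem of Chen, Liu and Vigoda~\cite{CLV21}. On graphs of bounded degree, the mixing time is $O(n\log n)$ provided that, under every feasible pinning,
\begin{itemize}
\item the configurations of positive weight are connected by single-vertex changes;
\item all nonzero vertex marginals are bounded below by a constant;
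\item the largest eigenvalue of the matrix with entries $\mu(\sigma_u=b\mid\sigma_v=a)-\mu(\sigma_u=b)$ for $u\neq v$, and $0$ for $u=v$, is bounded by a constant.
\end{itemize}
The first condition follows from $(\Delta+1)$-permissiveness by the recoloring argument in Lemma~\ref{lem:nbhd}. The second is Lemma~\ref{lem:lower}. For the third, the absolute sum of the row indexed by $(v,a)$ is at most $2I(v;g)$ for some $g=\frac12\sum_{u\ne v,b}\pm\one[\sigma_u=b]$. This is bounded by coupling independence.
\end{proof}

\subsection{Stability of spatial mixing}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
By Theorem~\ref{thm:mix} we may choose $R$ with $\kappa\le1/2$. We use primes for the quantities of the system $(A',\lambda')$. It has the same locally feasible assignments as $(A,\lambda)$, and it is nonsingular if it is close enough. Its true marginals form an estimator $\hat p$ for $(A,\lambda)$. Let $\delta\le1$ be the error of this estimator.

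In the construction of $\hat p^+$, the assignment $\eta$ now has exactly the law of $\sigma_S$ under $\mu'_\Omega$. Hence $\mu'_{\Omega,v}=\E\,\mu'_{\Omega^\eta,v}$, while $\hat p^+(\Omega,v)=\E\,\mu_{\Omega^\eta,v}$. There are finitely many pinned balls of radius $R$ up to isomorphism. So these two distributions differ by at most a quantity $\omega$, uniform in $\Omega$ and $v$, that tends to $0$ as $(A',\lambda')\to(A,\lambda)$.

Lemma~\ref{lem:step} gives $\delta\le\omega+\delta/2$, and so $\delta\le2\omega$. Conditional marginals are marginals of instances, so $T'(R)\le T(R)+4\omega\Delta^R$. When $\omega$ is small, the system $(A',\lambda')$ therefore satisfies (c), and hence (a).
\end{proof}

\end{document}
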